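\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Qz}{Q_{\mathrm{zip}}}
\newcommand{\Qf}{Q_{\mathrm{full}}}
\newcommand{\Qc}{Q_{\mathrm{cone}}}
\newcommand{\UI}{UIHPQ$_{\mathrm S}$}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\cD}{\mathcal D}
\newcommand{\Dh}{\widehat{\mathcal D}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\ep}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Convergence of the self-avoiding walk on uniformized\\ random quadrangulations to SLE$_{8/3}$}
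\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gwynne and Miller showed that an infinite random quadrangulation decorated by a self-avoiding walk (SAW) converges, as an abstract curve-decorated metric measure space, to SLE$_{8/3}$ on $\sqrt{8/3}$-Liouville quantum gravity. We prove that this convergence holds in conformal coordinates. Glue the quadrangulation from unit squares and map it conformally onto the half-plane. Then the SAW converges to chordal SLE$_{8/3}$ in the uniform topology, jointly with the area measure and the graph distance. We prove the same for the one-sided and two-sided whole-plane walks. The proof takes as an input the recent theorem that undecorated uniform maps of the sphere converge under uniformization. That theorem gives no control across the walk, and our main estimate, a bound on the extremal length of paths crossing the walk, supplies this control.
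\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{Self-avoiding walk on random quadrangulations}

Cutting a quadrangulation along a self-avoiding walk (SAW) produces quadrangulations with simple boundary. Accordingly, the infinite-volume limits of uniform SAW-decorated quadrangulations are obtained by gluing copies of the uniform infinite half-plane quadrangulation with simple boundary, or \UI{}, along boundary rays \cite{CC}. Gwynne and Miller \cite{GM} proved that these glued maps converge to metric gluings of Brownian half-planes in the local Gromov--Hausdorff--Prokhorov--uniform (GHPU) topology. By \cite{GMglue}, the limits are $\sqrt{8/3}$-Liouville quantum gravity (LQG) surfaces decorated by SLE$_{8/3}$-type curves. Finite-volume versions, in the same type of topology, appear in \cite{GMdisk,AHS}.

In these results SLE$_{8/3}$ appears only after the limit has been taken and the limiting space has been embedded in the plane. They do not say whether the discrete walk, drawn using the conformal structure of the discrete surface, is close to an SLE$_{8/3}$. Statements of this stronger kind are the form in which the link between planar maps, LQG and SLE was conjectured in \cite[Section 6]{DS} and \cite[Section 2]{She}. We prove this statement for each of the three models of \cite{GM}.

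\subsubsection{Conformal embeddings of random planar maps}

Convergence to LQG under a discrete conformal embedding is known for uniform triangulations under the Cardy embedding \cite{HS}. Recent preprints establish it for tree-weighted maps under circle packing and uniformization \cite{HY}, for uniform simple triangulations under circle packing \cite{HWWM}, and for spherical Fortuin--Kasteleyn (FK) maps under uniformization \cite{OAI}. The case $q=1$ of \cite{OAI} covers undecorated uniform quadrangulations, and we will use it. To our knowledge, no result of this type was available for the SAW.

The SAW does not follow formally from the undecorated case. Even if each of two surfaces converges conformally, their gluing need not, since conformal welding is not continuous under uniform convergence of the gluing map. The extremal length of the paths crossing the interface depends on the geometry at every scale down to that of a single edge, and the interface might act as an insulator in the limit. We show that it does not.

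\subsection{Main results}

We view a quadrangulation as a Riemann surface by gluing unit squares, one for each face. We extend its graph distance $d$ to the faces as in Section~\ref{sec-notation}. Let $Q_-,Q_+$ be independent \UI{}'s, with unit-speed boundary paths $\beta_\pm:\mathbb R\to\partial Q_\pm$ passing through the root vertices at time $0$. Define
\begin{itemize}
\item $\Qz$ by identifying $\beta_-(t)$ with $\beta_+(t)$ for $t\ge0$;
\item $\Qf$ by identifying $\beta_-(t)$ with $\beta_+(t)$ for $t\in\mathbb R$;
\item $\Qc$ from $Q_+$ alone, by identifying $\beta_+(t)$ with $\beta_+(-t)$.
\end{itemize}
We write $Q_*$ for any of these surfaces and $\lambda$ for the gluing interface, which is the SAW. In the first two cases $Q_-$ lies to the left of $\lambda$. Put $\cD=\overline{\mathbb H}$ for $\Qz$ and $\cD=\mathbb C$ otherwise.

Suppose $\phi:Q_*\to\cD$ is a conformal homeomorphism with $\phi(\lambda(0))=0$. For $r\in\mathbb N$ let
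\begin{equation}\label{eqn-triple}
\mu_r=\frac{8}{9r^4}\,\phi_*(\text{area}),\qquad \eta_r(t)=\phi(\lambda(r^2t)),\qquad D_r(z,w)=\frac1r\,d(\phi^{-1}z,\phi^{-1}w).
\end{equation}
These are the scalings of \cite{GM} with $n=9r^4/8$. Call a measure $\mu$ on $\cD$ \emph{normalized} if $\inf\{s:\mu(|z|<s)>1\}=1$. For each $r$ we multiply $\phi$ by the positive constant which makes $\mu_r$ normalized. If $\cD=\mathbb C$, we also apply an independent uniform rotation.

Quantum surfaces, with $\gamma=\sqrt{8/3}$, are embedded by the same rule, with marked points $0$ and $\infty$. The constants in their area $\mu_h$, length and metric $D_h$ are chosen so that the weight-$2$ quantum wedge is the Brownian half-plane. Convergence of triples \eqref{eqn-triple} means vague convergence of measures, uniform convergence of curves in the spherical metric, and locally uniform convergence of distance functions.

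\subsubsection{Chordal case}

Let $(\mathbb H,h,0,\infty)$ be a weight-$4$ quantum wedge. Let $\eta$ be a chordal SLE$_{8/3}$ from $0$ to $\infty$, sampled independently of $h$ and then parameterized by quantum length.

\begin{thm}\label{thm-chordal}
Almost surely there is a conformal homeomorphism $\phi:\Qz\to\overline{\mathbb H}$ with $\phi(\lambda(0))=0$, and
\[
(\mu_r,\eta_r,D_r)\to(\mu_h,\eta,D_h)\quad\text{in law as }r\to\infty .
\]
In particular, the conformally embedded SAW converges in law to chordal SLE$_{8/3}$.
\end{thm}

\subsubsection{Whole-plane cases}

For $\Qf$, let $h$ be a weight-$4$ quantum cone. Let $\eta$ be a whole-plane SLE$_{8/3}(2)$ from $\infty$ to $0$, followed by a chordal SLE$_{8/3}$ from $0$ to $\infty$ in its complement. For $\Qc$, let $h$ be a weight-$2$ quantum cone and $\eta$ a whole-plane SLE$_{8/3}$ from $0$ to $\infty$. In both cases $\eta$ is sampled independently of $h$ and parameterized by quantum length, with $\eta(0)=0$.

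\begin{thm}\label{thm-plane}
Almost surely $\Qf$ and $\Qc$ are conformally equivalent to $\mathbb C$. In both cases $(\mu_r,\eta_r,D_r)\to(\mu_h,\eta,D_h)$ in law as $r\to\infty$.
\end{thm}

These theorems strengthen \cite[Theorems 1.1--1.3]{GM}, which are used in the proof. The assertions about conformal type are part of what we prove. The theorem of Gill and Rohde \cite{GR} does not give them, since it concerns maps seen from a uniform vertex.

\begin{remark}
Our proofs depend on the preprint \cite{OAI}, through Theorem~\ref{thm-sphere} below and nowhere else. As in \cite{GM}, the convergence is for the joint law of the map and the walk. We do not treat finite volume or other discrete embeddings.
\end{remark}

\subsection{Outline}

In \textbf{Section~\ref{sec-prelim}} we state the results that we use. In \textbf{Section~\ref{sec-interior}} we place a large piece of the \UI{} inside a uniform quadrangulation of the sphere. This identifies the limiting conformal structure away from the boundary. It also shows that, for every conformal metric, the interior contains a fine connected net of controlled length.

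\textbf{Section~\ref{sec-cross}} contains the main estimate. With high probability, every conformal metric of area $1$ admits a path of length at most $K$ crossing the interface at a given scale, with $K$ independent of the scale. The proof is an induction on scales. Of two disjoint smaller crossing regions, one has area at most $1/2$, and so offers a crossing of length $K/\sqrt2$. The nets extend this crossing at a cost which does not depend on $K$.

In \textbf{Section~\ref{sec-equi}} we join crossings into rings and find many rings around every point of the interface. This gives equicontinuity of the uniformizing maps. The peeling scheme across scales is adapted from \cite[Section 6]{GM}. Controlling a welding by annuli at many scales is the strategy of \cite{AJKS,KMS} in the continuum. In \textbf{Section~\ref{sec-proof}} we show that each subsequential limit is a homeomorphism which is conformal off $\eta$, and conclude by removability.

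\section{Preliminaries}\label{sec-prelim}

\subsection{Notational conventions}\label{sec-notation}

To extend the graph distance $d$, we identify each face with a round hemisphere whose equator has length $4$. This gives a geodesic metric which agrees with the graph distance on vertices. We write $B_r(A;Q)$, or $B_r(A)$, for the open $r$-neighborhood of $A$ in $Q$. The \emph{height} of a point in a half-plane quadrangulation is its distance to the boundary of that quadrangulation. We write $|I|$ for the number of edges of an arc $I$. The law of the \UI{} is invariant under reflection and under shifting the root along the boundary. We call $Q_\pm$ the \emph{sheets} of $Q_*$.

A \emph{weight} is a locally square integrable Borel function $\rho$ with values in $(0,\infty]$. We set $\len_\rho(\Gamma)=\int_\Gamma\rho\,ds$ and $\|\rho\|_A=(\int_A\rho^2)^{1/2}$. These integrals use the flat metric of the squares. The set $\Dh=\cD\cup\{\infty\}$ carries the spherical metric.

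We often pass to a subsequence and use Skorokhod's theorem to make countably many tight sequences converge almost surely. We call the result a \emph{realization}. In a realization there is one copy of each discrete map for each $r$; we suppress this in the notation.

\subsection{The metric scaling limit}\label{sec-metric}

Under the scalings \eqref{eqn-triple}, $Q_\pm$ converge in the local GHPU topology to independent Brownian half-planes $X_\pm$ \cite[Theorem 1.12]{GMhalf}. In a realization, the rescaled copies of $Q_\pm$ and $X_\pm$ can be embedded in a common proper metric space in which balls, measures and boundary paths converge \cite[Proposition 1.9]{GMhalf}. This gives a meaning to $z_r\to z$ for $z_r\in Q_\pm$ and $z\in X_\pm$.

Each $X_\pm$ is a weight-$2$ quantum wedge. So it is homeomorphic to $\overline{\mathbb H}$ and has a conformal structure. Welding along the rays prescribed by $Q_*$ gives the decorated surface $(\cD,h,\eta)$ of our theorems \cite{She,DMS}, and $D_h$ is the quotient metric \cite{GMglue}. We use the main result of \cite{GM} in the joint form proved in Section 7 of that paper, together with the tightness estimates of its Section 5. Namely, a realization can be chosen so that a.s.:
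\begin{itemize}
\item[(M1)] If $z_r\to z$ and $w_r\to w$, in either sheet, then $r^{-1}d(z_r,w_r;Q_*)\to D_h(z,w)$.
\item[(M2)] Every sequence $z_r$ with $d(z_r,\lambda(0);Q_*)=O(r)$ has a convergent subsequence.
\item[(M3)] If $d(\beta_\pm(t_r),\beta_\pm(0);Q_\pm)=O(r)$, then $t_r=O(r^2)$.
\end{itemize}
By (M3), rescaled heights converge along convergent sequences of points.

We also use the removability of $\eta$, on which the uniqueness of these weldings rests \cite{JS,RS,She,DMS}: a.s., every homeomorphism of $\Dh$ which is conformal off $\eta$ is conformal.

\subsection{Peeling clusters}

Let $Q$ be a \UI{} and $I\subset\partial Q$ an arc. Starting from $I$, repeat the following $r$ times: add every face with a vertex in the current set, and then add the bounded components of the complement. Call the result $\cC_r(I)$.

\begin{lem}\label{lem-cluster}
Let $I$ be deterministic with $1\le|I|\le r^2$. The cluster $\cC_r(I)$ contains $B_r(I)$ and meets $\partial Q$ in an arc $\widehat I$. Removing it leaves a quadrangulation $Q'$, whose boundary is obtained from $\partial Q$ by replacing $\widehat I$ with an arc $I'\subset B_{3r}(\widehat I)$. Given $\cC_r(I)$, the map $Q'$ is a \UI{}. For a universal constant $A_0$,
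\begin{equation}\label{eqn-moment}
\mathbb E\big[(|\widehat I|+|I'|)^{4/3}\big]\le A_0r^{8/3}.
\end{equation}
\end{lem}

\begin{proof}
Apply \cite[Lemmas 4.2--4.4 and Proposition 5.1]{GM} to an initial arc on an unglued boundary ray of $\Qz$. Their cluster equals $\cC_r(I)$ unless it reaches the glued ray. Send the arc to infinity along the unglued ray and use Fatou's lemma.
\end{proof}

\subsection{Conformal structure of Brownian surfaces}

Let $S_N$ be a uniform rooted quadrangulation of the sphere with $N$ faces.

\begin{thm}[\cite{OAI}, with \cite{Leh}]\label{thm-sphere}
There are a constant $c>0$ and random conformal homeomorphisms $\Phi_N:S_N\to\Ch$ such that
\[
\big(N^{-1}(\Phi_N)_*(\mathrm{area}),\ cN^{-1/4}d(\Phi_N^{-1}\cdot,\Phi_N^{-1}\cdot)\big)
\]
converges in law, in the weak and uniform topologies, to the area measure and metric of a unit-area $\sqrt{8/3}$-quantum sphere.
\end{thm}

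Here is how this follows from the cited statements. For $q=1$, the FK map $M_N$ is uniform among rooted maps with $N$ edges. Theorem 1.1 of \cite{OAI} concerns the surface glued from its $4N$ equilateral flag triangles, uniformized using three points sampled from its area measure. It asserts three things. The normalized area converges to that of the quantum sphere. Jointly, for some deterministic $a_N$, the set $\{(\Phi_Nu,\Phi_Nv,a_Nd_{M_N}(u,v)):u,v\in V(M_N)\}$ converges in the Hausdorff sense to the graph of the LQG metric. Finally, the largest diameter of an embedded triangle tends to zero in probability.

Tutte's bijection turns $M_N$ into $S_N$, and the four flags at an edge of $M_N$ form a face of $S_N$. Map each flag conformally onto a right isosceles triangle, with the right angle at the midpoint of the edge. These maps agree on common sides by reflection, so the flag surface is conformally equivalent to $S_N$. By \cite{Leh}, the graph distances of $M_N$ and $S_N$ differ uniformly on $V(M_N)$ by $o(N^{1/4})$ in probability. Since $N^{-1/4}\diam S_N$ has a positive limit in law \cite{LG,Mie}, the sequence $a_NN^{1/4}$ has a positive finite limit. The statement about triangles extends the convergence from vertices to all points. The LQG metric here is a constant multiple of the metric of the Brownian map \cite{GMuniq}.

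We next recall that the metric and the measure determine the conformal structure locally. Poisson--Voronoi tessellations are used for the same purpose in \cite[Section 12]{HWWM}.

\begin{lem}\label{lem-rigid}
Couple a Brownian half-plane $X$ and a unit-area quantum sphere $S$ in any way, and fix $c_1,c_2>0$. Almost surely the following holds. Let $G$ be any homeomorphism from a connected open subset of $X\setminus\partial X$ onto an open subset of $S$ which locally multiplies distances by $c_1$ and multiplies area by $c_2$. Then $G$ is conformal or anticonformal.
\end{lem}

\begin{proof}
On either surface, take a Poisson process of intensity $t$ times area, and run simple random walk on its Voronoi cells. By \cite[Theorem 1.1]{GMS}, as $t\to\infty$ the conditional law of the walk converges in probability to that of Brownian motion, modulo time change and locally uniformly in the starting point. Choose $t_k\to\infty$ so that, for a.e.\ pair of surfaces, this convergence holds with intensities $t_k$ on $X$ and $t_k/c_2$ on $S$. Fix such a pair, and then fix $G$.

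Couple the Poisson processes so that they correspond under $G$ on its domain. Let $V$ be a Jordan domain whose closure lies in that domain. The cells near $\overline V$ shrink as $k\to\infty$, so with probability tending to one $G$ carries them to the cells near $G(\overline V)$. The two walks can then be coupled until they exit. Brownian motion leaves the closure of a Jordan domain as soon as it hits the boundary. Hence $G$ carries harmonic measure in $V$ from any point $z$ to harmonic measure in $G(V)$ from $G(z)$. It follows that $G$ pulls back harmonic functions to harmonic functions. In local coordinates $G$ and $G^2$ are then harmonic, so $\partial G\cdot\bar\partial G=0$. One of the two factors vanishes identically.
\end{proof}

\section{Conformal structure away from the boundary}\label{sec-interior}

In this section $Q$ is a single \UI{} with boundary path $\beta$, and $X$ is its scaling limit. We construct convergent conformal charts in the interior of $Q$ and use them to build nets.

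\subsection{Comparison with the sphere}

\begin{lem}\label{lem-plant}
For each $\ep>0$ there is $M\in\mathbb N$ such that the following holds for large $r$ and every arc $I$ with $1\le|I|\le r^2$. One can couple $Q$ and $S_{Mr^4}$ so that, with probability at least $1-\ep$, the union of the faces meeting $B_r(I)$ embeds as a subcomplex of $S_{Mr^4}$.
\end{lem}

\begin{proof}
The number of quadrangulations with $m$ faces and a simple boundary of length $2\ell$ is asymptotic to $C_\ell12^mm^{-5/2}$ as $m\to\infty$, and $C_\ell\sim\mathrm{const}\cdot\ell^{1/2}(9/2)^\ell$ \cite{BG,CM}. Consider a possible value of $\cC_r(I)$ with $f$ faces and $|I'|-|\widehat I|=2\Delta$. In the uniform infinite planar quadrangulation (UIPQ) of the $2\ell$-gon, it has probability $12^{-f}C_{\ell+\Delta}/C_\ell$, provided $|\widehat I|<2\ell$. In $Q$ it has probability $12^{-f}(9/2)^\Delta$. By \eqref{eqn-moment}, there is $M_1$ such that for $\ell\ge M_1r^2$ the two clusters can be coupled to agree with probability at least $1-\ep/3$.

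The hull of radius $s$ in the UIPQ has a simple boundary, whose length divided by $s^2$ has a positive limit in law. Given the hull, its exterior is the UIPQ of a polygon \cite[Theorem 2 and Section 6]{CL17}. So for some $M_2$, the hull of radius $M_2r$ has perimeter at least $2M_1r^2$ with probability at least $1-\ep/3$. Place $I$ on its boundary and apply the coupling above. The faces meeting $B_r(I)$ then lie within distance $(M_2+2)r$ of the root of the UIPQ. By \cite{CL14}, if $M$ is large, the balls of radius $(M_2+3)r$ in the UIPQ and in $S_{Mr^4}$ can be coupled to agree with probability at least $1-\ep/3$.
\end{proof}

Let $I_r=\beta([0,j_r])$, where $1\le j_r\le r^2$ and $j_r/r^2$ converges, and let $I\subset\partial X$ be the limiting arc or point. For $R\in\mathbb N$ put
\[
O_r=B_{Rr}(I_r)\setminus\partial Q,\qquad O=B_R(I)\setminus\partial X .
\]
The set $O$ is connected, since removing the boundary does not disconnect a connected open subset of a bordered surface.

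\begin{prop}\label{prop-chart}
Given $\ep>0$, there are a realization and an event of probability at least $1-\ep$ on which the following holds. For large $r$ there are conformal embeddings $\psi_r:O_r\to\Ch$. Every subsequence has a further subsequence for which there is a conformal or anticonformal embedding $G:O\to\Ch$ such that:
\begin{enumerate}
\item if $z_r\to z\in O$, then $\psi_r(z_r)\to G(z)$;
\item if $w_r\to G(z)$ with $z\in O$, then $w_r\in\psi_r(O_r)$ for large $r$, and $\psi_r^{-1}(w_r)\to z$.
\end{enumerate}
This can be arranged for countably many pairs $(R,\ep)$ in one realization.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem-plant} at scale $Rr$. Take a realization in which the convergence in Theorem~\ref{thm-sphere} holds a.s.\ and the indicator that the coupling succeeds also converges. For countably many pairs, use one sphere for each pair. On the event of eventual success, let $\psi_r$ be the inclusion of $O_r$ in the sphere followed by $\Phi_N$.

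If $B_{3s}(y)\subset O_r$, the inclusion maps $B_s(y)$ isometrically onto the corresponding ball of the sphere. By Theorem~\ref{thm-sphere} and a diagonal argument, we get a subsequential limit $G$ satisfying (1), and $G$ locally multiplies distances by a deterministic constant.

Let $w_r\to G(z)$ and $z_r\to z$. The distance in the sphere between $\Phi_N^{-1}(w_r)$ and $z_r$ is $o(r)$. By the statement about balls, $\Phi_N^{-1}(w_r)$ lies in $O_r$, at distance $o(r)$ from $z_r$ in $Q$. This proves (2), which implies that $G$ is injective. By invariance of domain $G$ is open. By (1), (2) and the convergence of both area measures, $G$ multiplies area by a deterministic constant. Now apply Lemma~\ref{lem-rigid}.
\end{proof}

\subsection{Nets}

\begin{defn}
Let $\mathsf{Net}(I,r,\delta,C)$ be the following event. For every weight $\rho$ there is a connected finite graph of rectifiable arcs in $B_r(I)\setminus\partial Q$, of total $\rho$-length at most $C\|\rho\|_{B_r(I)}$, which meets every path of $d$-diameter at least $\delta r$ contained in
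\begin{equation}\label{eqn-region}
\{z:d(z,I)\le r/2,\ d(z,\partial Q)\ge\delta r\}.
\end{equation}
We call such a graph a \emph{net}.
\end{defn}

Events of this kind depend on a finite part of the map, so they are measurable despite the quantifier over $\rho$.

\begin{lem}\label{lem-net}
For $\delta,\ep\in(0,1)$ there is $C$ such that $\mathbb P[\mathsf{Net}(I,r,\delta,C)]\ge1-\ep$ for all large $r$, uniformly over arcs with $1\le|I|\le r^2$.
\end{lem}

\begin{proof}
Otherwise there are $r\to\infty$, arcs $I_r$ as above, and $C_r\to\infty$ such that the event fails with probability more than $\ep$. Apply Proposition~\ref{prop-chart} with $R=1$ and $\ep/2$. With positive probability, its conclusion holds and the event fails for infinitely many $r$. Extract $G$ along these values. We obtain a contradiction by constructing nets with a bounded constant.

Rotate the sphere so that $G(O)\subset\mathbb C$. Choose a compact connected set $\cK\subset O$ containing all $z$ with $d(z,I)\le1/2$ and $d(z,\partial X)\ge\delta$. Choose $t>0$ so small that the closed Euclidean $10t$-neighborhood $V$ of $G(\cK)$ lies in $G(O)$, and that $|G(z)-G(w)|>4t$ whenever $z,w\in\cK$ and $d(z,w)\ge\delta$. Let $V_0$ be the closed $t$-neighborhood of $G(\cK)$. For large $r$ we have $V\subset\psi_r(O_r)$. Moreover, $\psi_r$ maps every path of diameter at least $\delta r$ in \eqref{eqn-region} to a path in $V_0$ of Euclidean diameter more than $3t$.

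Transport $\rho$ to a weight $\widetilde\rho$ on $V$ by $\psi_r$, preserving lengths and $L^2$ norms. Divide the plane into horizontal strips of width $t$. In each strip choose a horizontal line which avoids the images of vertices, and whose $\widetilde\rho$-length in $V$ is at most the average over the strip. Do the same vertically. The total length of these lines in $V$ is at most
\[
\frac2t\int_V\widetilde\rho\le\frac2t\,\mathrm{area}(V)^{1/2}\|\rho\|_{B_r(I_r)} .
\]
The lines cut the plane into closed rectangles of diameter less than $3t$. Take the union of the boundaries of those which meet $V_0$. It lies in $V$, it is connected because $V_0$ is, and it meets every path in $V_0$ of diameter more than $3t$. Its preimage under $\psi_r$ is a net, with a constant independent of $r$.
\end{proof}

\section{Crossing the gluing interface}\label{sec-cross}

In this section we work in $\Qf$. For $x\in\mathbb Z$ let $e_x=\lambda([x,x+1])$ and
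\[
U(x,r)=B_r(e_x;Q_-)\cup B_r(e_x;Q_+).
\]

\begin{defn}
Let $a\in(0,1)$. The edge $e_x$ is \emph{$(r,a,K)$-passable} if for every weight $\rho$ there is a path $\Gamma$ in $U(x,r)$, from a point of $Q_-$ of height more than $ar$ to a point of $Q_+$ of height more than $ar$, with $\len_\rho(\Gamma)\le K\|\rho\|_{U(x,r)}$.
\end{defn}

This event is determined by the two clusters $\cC_{2r}(e_x)$ in $Q_\pm$, and its probability does not depend on $x$.

\begin{prop}\label{prop-pass}
For each $\alpha>0$ there are $a\in(0,1/8)$ and $K,r_*<\infty$ such that $e_0$ is $(r,a,K)$-passable with probability at least $1-\alpha$ for every integer $r\ge r_*$.
\end{prop}

We first record some choices which will be used twice. Given $\ep>0$, we can choose $b,a\in(0,1/8)$ and then $\theta\in(0,1/8)$ such that, for large $r$ and $s=\lceil\theta r\rceil$, each of the following holds in a \UI{} with probability at least $1-\ep$.
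\begin{itemize}
\item[(G1)] $\beta([-2br^2,2br^2])\subset B_{r/8}(\beta(0))$.
\item[(G2)] $B_{r/4}(\beta(0))$ contains a point of height more than $2ar$.
\item[(G3)] The cluster $\cC_{2s}(\beta([0,1]))$ has $|\widehat I|\le br^2/4$.
\end{itemize}
The first two follow from Section~\ref{sec-metric}, and the third from \eqref{eqn-moment}.

\begin{proof}[Proof of Proposition~\ref{prop-pass}]
Assume $\alpha\le1/6$. Take $\ep=\alpha/100$, choose $b,a,\theta$ as above, and put $\delta=a\theta/2$. Let $C$ be given by Lemma~\ref{lem-net} for $\delta$ and $\ep$. Take $r_*$ large enough for all these estimates and so that $s\le r/4$ for $r\ge r_*$. None of these choices involves $K$.

\step{Step 1: the initial scales.}
Let $r_*\le r<r_*/\theta$, and suppose (G2) holds in both sheets. The interiors of the two balls forming $U(0,r)$, together with the interior of $e_0$, form a connected open set. It contains a disk of points of height more than $ar$ in each sheet. The paths joining two disks in a connected Riemann surface have finite extremal length, so $e_0$ is passable with some finite random constant. There are only finitely many such $r$. We can therefore fix $K\ge7C$ so that the proposition holds for all of them.

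\step{Step 2: two passable edges at the previous scale.}
Let $r\ge r_*/\theta$, and assume the proposition at scale $s=\lceil\theta r\rceil\in[r_*,r)$. Put $x_i=i\lfloor br^2\rfloor$ for $i=-1,0,1$. Going from left to right, reveal in each sheet the cluster $\cC_{2s}(e_{x_i})$ of the part which is still unexplored. After each step, parameterize the new boundary to agree with the old one to the right of the cluster. By Lemma~\ref{lem-cluster}, the three pairs of clusters are independent, and each has the law of the pair at $e_0$.

Outside an event of probability $6\ep$, all six clusters satisfy the bound in (G3). Then no cluster touches the boundary exposed by an earlier one. So the balls of radius $2s$ which they contain are the balls of the original sheets, and the three sets $U(x_i,s)$ are disjoint. Hence, outside an event of probability $3\alpha^2+6\ep$, these sets are disjoint and at least two of the edges $e_{x_i}$ are $(s,a,K)$-passable.

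We also require (G1), (G2) and $\mathsf{Net}(e_0,r,\delta,C)$ in both sheets. The total probability of failure is at most $3\alpha^2+12\ep\le\alpha$.

\step{Step 3: extending a crossing.}
Suppose all of this holds, and let $\|\rho\|_{U(0,r)}=1$. One of the two passable edges has $\|\rho\|_{U(x_i,s)}\le1/\sqrt2$. It provides a path $\Gamma$ with $\len_\rho(\Gamma)\le K/\sqrt2$. Let $\mathcal N_\pm$ be nets for $\rho$ in $Q_\pm$.

Consider the initial segment of $\Gamma$, up to the first time its height equals $as/2$. It lies in $Q_-$, its diameter and height are at least $as/2\ge\delta r$, and by (G1) it lies within distance $r/2$ of $e_0$. So it meets $\mathcal N_-$. Similarly, a final segment of $\Gamma$ meets $\mathcal N_+$. Next, from the point given by (G2), follow a geodesic toward the boundary for distance $\delta r$. This path lies in \eqref{eqn-region} and stays at height more than $ar$. Thus each net contains a point of height more than $ar$.

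The connected set $\mathcal N_-\cup\Gamma\cup\mathcal N_+\subset U(0,r)$ therefore contains a path of the required kind, with $\rho$-length at most $K/\sqrt2+2C\le K$. This completes the induction.
\end{proof}

\section{Equicontinuity along the interface}\label{sec-equi}

We now use Proposition~\ref{prop-pass} to control the uniformizing map at all boundary points of the sheets simultaneously. Once we know that $Q_*$ is conformally equivalent to $\cD$, let $\phi_r:Q_*\to\cD$ be a conformal homeomorphism with
\[
\phi_r(\lambda(0))=0,\qquad|\phi_r(\lambda(r^2))|=1 .
\]
Let $\omega_r(L,\delta)$ be the supremum of the spherical diameters of $\phi_r(B_{\delta r}(\beta_\pm(t);Q_\pm))$ over $|t|\le Lr^2$ and over the sheets. Let $\omega_r^\infty(R)$ be the supremum of the spherical distance from $\phi_r(z)$ to $\infty$, over all $z\in Q_\pm$ which can be joined to $\beta_\pm([Rr^2,\infty))$ by a path in $Q_\pm\setminus B_{Rr}(\beta_\pm(0);Q_\pm)$.

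\begin{prop}\label{prop-equi}
Almost surely $Q_*$ is conformally equivalent to $\cD$. For all $L,\ep>0$,
\[
\lim_{\delta\to0}\limsup_{r\to\infty}\mathbb P[\omega_r(L,\delta)>\ep]=0,\qquad
\lim_{R\to\infty}\limsup_{r\to\infty}\mathbb P[\omega_r^\infty(R)>\ep]=0 .
\]
\end{prop}

We treat $\Qf$ and $\Qz$ first, and $\Qc$ in Section~\ref{sec-cone}.

\subsection{Existence of a ring}

Take independent \UI{}'s $Q'_\pm$ with deterministic boundary arcs $I_\pm$. Glue the two boundary rays to the left of these arcs to each other, and likewise the two rays to the right. The complement $\cA$ of $I_-\cup I_+$ in the resulting surface is a topological annulus. Put $U=B_r(I_-;Q'_-)\cup B_r(I_+;Q'_+)$. Let $\mathsf{Ring}(r,C)$ be the event that for every weight $\rho$ there is a closed curve $\sigma\subset U\cap\cA$ which goes once around $\cA$ and has $\len_\rho(\sigma)\le C\|\rho\|_U$. This event is determined by the clusters $\cC_r(I_\pm)$.

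\begin{lem}\label{lem-ring}
For each $\alpha>0$ there are $C$ and $r_*$ such that $\mathbb P[\mathsf{Ring}(r,C)]\ge1-\alpha$ whenever $r\ge r_*$ and $1\le|I_\pm|\le r^2$.
\end{lem}

\begin{proof}
Let $\ep=\alpha/20$. Take $a,K$ from Proposition~\ref{prop-pass} with failure probability $\ep$, and take $b,\theta,s$ as in (G1) and (G3). On each glued ray, consider the edge at boundary distance $\lfloor br^2\rfloor$ from $I_\pm$. With probability at least $1-12\ep$, the following all hold.
\begin{itemize}
\item In both sheets, these two edges lie within distance $r/8$ of $I_\pm$.
\item Their balls of radius $2s$ meet the boundary only in their own rays.
\item Both edges are $(s,a,K)$-passable. By the previous item, this event is the same as when the sheets are aligned at the edge and glued along their whole boundaries.
\item $\mathsf{Net}(I_\pm,r,a\theta/2,C_1)$ holds in both sheets, with $C_1$ from Lemma~\ref{lem-net}.
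\end{itemize}
Given $\rho$, we obtain a left crossing and a right crossing. As in Step 3 above, each meets both nets. Form a closed curve by following the left crossing from $\mathcal N_-$ to $\mathcal N_+$, then $\mathcal N_+$, then the right crossing back to $\mathcal N_-$, and then $\mathcal N_-$. The left crossing avoids the right ray, the right crossing avoids the left ray, and the nets avoid both. So the curve goes once around $\cA$. Its length is at most $(2K+2C_1)\|\rho\|_U$.
\end{proof}

\subsection{Rings at many scales}

Fix $\alpha$, and let $C,r_*$ be as in Lemma~\ref{lem-ring}. Let $J$ be an arc of the interface of $\Qf$ with $m_0=|J|\ge r_*^2$. Put $Q^0_\pm=Q_\pm$ and $I^0_\pm=J^0=J$. At step $k\ge0$, set $r_k=\lceil\sqrt{m_k}\rceil$ and reveal the clusters $\cC_{r_k}(I^k_\pm)$ in $Q^k_\pm$. Then define:
\begin{itemize}
\item $Q^{k+1}_\pm$, the unexplored maps;
\item $J^{k+1}$, the smallest arc of the interface containing $J^k$ and all interface edges in either cluster;
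\item $I^{k+1}_\pm$, the arc of $\partial Q^{k+1}_\pm$ between the endpoints of $J^{k+1}$;
\item $m_{k+1}$, which is $m_k$ plus the sum of $|\widehat I|+|I'|$ over the two clusters.
\end{itemize}
By induction, $|J^k|$ and $|I^k_\pm|$ are at most $m_k$. Given the first $k$ steps, $Q^k_\pm$ are independent \UI{}'s, glued outside $I^k_\pm$ as in Lemma~\ref{lem-ring}. Let $\cA^k\subset\Qf$ be the corresponding annulus and $H^k=\Qf\setminus\cA^k$. The sets $H^k$ are compact and increasing, and $H^1\supset B_{r_0}(J;Q_\pm)$.

Call step $k$ \emph{good} if $\mathsf{Ring}(r_k,C)$ holds for $(Q^k_\pm,I^k_\pm)$. The rings at a good step lie in $H^{k+1}\setminus H^k$ and separate $H^k$ from $\cA^{k+1}$. Each step is good with conditional probability at least $1-\alpha$. Together with \eqref{eqn-moment}, this gives
\begin{equation}\label{eqn-steps}
\mathbb E[m_k^{4/3}]\le A^km_0^{4/3},\qquad
\mathbb P[\text{fewer than $k/2$ of steps $1,\dots,k$ are good}]\le(4\alpha)^{k/2}.
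\end{equation}
Here $A\ge2$ is universal. In particular it does not depend on $\alpha$.

We regard $\Qz$ as $\Qf$ cut along the negative half of the interface, and identify subsets of $\Qf$ with their preimages. Each $\cA^k$ remains connected after the cut. By the uniformization theorem, applied to the double in the case of $\Qz$, there is a conformal embedding $\phi:Q_*\to\Dh$ taking boundary to boundary, such that $T=\Dh\setminus\phi(Q_*)$ is either $\{\infty\}$ or $\Dh\cap\{|z|\ge1\}$.

\begin{lem}\label{lem-shrink}
Suppose at least $j\ge1$ of the steps $1,\dots,k$ are good. Then one of these steps has a ring $\sigma$ with the following property. Let $\Omega$ be the component of $\Dh\setminus\phi(\sigma)$ containing $\phi(\cA^{k+1})$. Then $T\subset\Omega$, and for every connected $E\subset H^1$,
\[
\min\{\diam\phi(E),\diam\Omega\}\le C'/\sqrt j,
\]
where $C'$ depends only on $C$.
\end{lem}

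\begin{proof}
Let $\rho$ be the spherical derivative of $\phi$, set equal to $\infty$ at vertices and on the cut, if there is one. Its squared $L^2$ norm is at most $4\pi$. The regions $H^{i+1}\setminus H^i$ are disjoint, so some good step has a ring $\sigma$ of $\rho$-length at most $l=C\sqrt{4\pi/j}$. The compact set $\phi(\sigma)$ has one-dimensional Hausdorff measure at most $l$.

The set $T$ is connected, misses $\phi(\sigma)$, and meets the closure of $\phi(\cA^{k+1})$. So $T\subset\Omega$. The component of $Q_*\setminus\sigma$ containing $E$ lies in the compact set $H^{k+1}$. Its image is therefore a component of $\Dh\setminus\phi(\sigma)$ other than $\Omega$.

We may assume $l<1/10$, by increasing $C'$. Since $\Dh$ is a sphere or a closed disk, it is unicoherent, so a single component of $\phi(\sigma)$ separates $\phi(E)$ from $\Omega$. This component has diameter at most $l$, and so lies in a closed spherical disk of radius $l$ centered in $\Dh$. The complement of this disk in $\Dh$ is connected. Hence $\phi(E)$ or $\Omega$ lies inside the disk.
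\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-equi} for $\Qf$ and $\Qz$]
Put $\kappa=1/(6\log A)$. Fix $\alpha<1/4$ so small that $(\kappa/2)\log(1/(4\alpha))\ge2$.

\step{Step 1: conformal type.}
Take $E=J$ to be a fixed arc of $\lambda([0,\infty))$. By \eqref{eqn-steps}, a.s.\ infinitely many steps are good. Since $\diam\phi(J)>0$, Lemma~\ref{lem-shrink} forces $\diam T=0$.

\step{Step 2: small scales.}
Let $u=\delta^2$. Cover $\lambda([-Lr^2,Lr^2])\subset\Qf$ by $O(1/u)$ arcs $J$ with $\lceil ur^2\rceil$ edges each, and let $k=\lfloor\kappa\log(1/u)\rfloor$. Fix $\tau\in(0,1]$. For large $r$ and each of these arcs, \eqref{eqn-steps} gives
\[
\mathbb P[m_{k+1}\ge\tau r^2]\le A^{k+1}(2u/\tau)^{4/3}=O(u^{7/6}).
\]
Also, the probability that fewer than $k/2$ steps are good is $O(u^2)$. By a union bound, with probability $1-O(u^{1/6})$ neither event occurs for any of the arcs.

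In this case no $J^{k+1}$ contains both $\lambda(0)$ and $\lambda(r^2)$. Apply Lemma~\ref{lem-shrink} to $\phi_r$. The set $\Omega$ contains $\infty$ and a point of modulus at most $1$, so its diameter is at least $\pi/2$. For small $u$ it follows that
\[
\diam\phi_r(B_{r_0}(J;Q_\pm))\le C'\sqrt{2/k}.
\]
Since $r_0\ge\delta r$ and $k\to\infty$ as $\delta\to0$, this proves the claim about $\omega_r$.

\step{Step 3: large scales.}
Take $E=J=\lambda([0,r^2])$, so that $\diam\phi_r(E)\ge\pi/2$. Fix a large $k$. With probability at least $1-(4\alpha)^{k/2}$, Lemma~\ref{lem-shrink} gives a ring $\sigma$ with $\diam\Omega\le C'\sqrt{2/k}$ and $\infty\in\Omega$.

By Lemma~\ref{lem-cluster} and induction, each point of $\sigma$ lies within distance $3(r_0+\dots+r_k)$ of $J^{k+1}$, measured in its own sheet. The variables $m_{k+1}/r^2$ are tight. By Section~\ref{sec-metric}, so are the diameters of $J^{k+1}$ in the sheets, divided by $r$. So for large $R$, with high probability every path in the definition of $\omega_r^\infty(R)$ avoids $\sigma$ and ends in $\cA^{k+1}$. Its image then lies in $\Omega$. This proves the claim about $\omega_r^\infty$.
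\end{proof}

\subsection{The one-sided whole-plane case}\label{sec-cone}

\begin{proof}[Proof of Proposition~\ref{prop-equi} for $\Qc$]
There is now one sheet, and we use two explorations.

\step{Arcs containing the tip.}
Consider one \UI{} with a boundary arc $I$, whose two complementary rays are glued to each other. The complement of $I$ is again an annulus. Lemma~\ref{lem-ring} holds in this setting, with $U=B_r(I)$. To see this, take the two edges at boundary distance $\lfloor br^2\rfloor$ on either side of $I$, which are glued to each other. Reveal their clusters of radius $2s$ one after the other, as in Step 2 of the proof of Proposition~\ref{prop-pass}. Outside an event of probability $2\ep$, they are disjoint and agree with two independent clusters. So Proposition~\ref{prop-pass} supplies a crossing of the glued ray. Its initial and final segments both meet a net in $B_r(I)$. Closing it up within that net gives a curve which goes once around the annulus.

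Now explore from $I^0=\beta_+([-j,j])$, with $m_0=2j$ and one cluster at each step. After each step, enlarge the arc so that its endpoints are again a glued pair $\beta_+(\pm j_k)$. The bounds \eqref{eqn-steps} and Lemma~\ref{lem-shrink} hold with the same proofs. Steps 1 and 3 above give the conformal type and the claim about $\omega_r^\infty$. Step 2, applied to a single arc, shows that
\begin{equation}\label{eqn-tip}
\diam\phi_r\big(B_{\sqrt v\,r}(\beta_+([-vr^2,vr^2]))\big)\to0
\end{equation}
in probability as $r\to\infty$ and then $v\to0$.

\step{Arcs away from the tip.}
Let $J$ be at distance at least $\tau r^2$ from $\lambda(0)$ along $\lambda$. It corresponds to two disjoint arcs of $\partial Q_+$. Run the two-sheet exploration from these arcs, at each step revealing the two clusters one after the other in the single unexplored map. By Lemma~\ref{lem-cluster}, each new cluster has the same conditional law as in the two-sheet exploration. As long as $m_{k+1}<\tau r^2$, neither cluster reaches the tip, so the two sides do not touch. Thus the two explorations can be coupled to have identical clusters, and identical sets $H^{k+1}$, on the event $\{m_{k+1}<\tau r^2\}$. Step 2 therefore applies to all such arcs $J$, for each fixed $\tau$. Taking $\tau=v/2$ and using \eqref{eqn-tip} proves the claim about $\omega_r$.
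\end{proof}

\section{Proof of main theorems}\label{sec-proof}

The assertions about conformal type are contained in Proposition~\ref{prop-equi}. We prove the convergence in all three cases together. For $\Qc$ there is only one sheet.

\begin{proof}[Proof of Theorems~\ref{thm-chordal} and~\ref{thm-plane}]
\mbox{}

\step{Step 1: choice of realization.}
From any sequence $r\to\infty$, extract a realization satisfying (M1)--(M3) and the following two conditions. First, Proposition~\ref{prop-chart} holds in each sheet, with $I_r$ the root edge and $(R,\ep)=(j,2^{-j})$ for all $j$. By the Borel--Cantelli lemma, a.s.\ the charts exist for all large $j$. Second, $\omega_r(L,1/j)$ and $\omega_r^\infty(j)$ converge a.s.\ for all $L,j\in\mathbb N$. Their limits are monotone in $j$, so by Proposition~\ref{prop-equi} they tend to zero a.s.\ as $j\to\infty$.

Fix an outcome for which all of this holds and $\eta$ is removable. Fix also an arbitrary further subsequence. We will pass to subsequences of it without comment.

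\step{Step 2: the limiting map.}
Extract the limit $G$ of each chart. The maps $\phi_r\circ\psi_r^{-1}$ are univalent, and are eventually defined near any compact subset of $G(O)$. They omit $0$, $\infty$ and a point of modulus $1$. By the theorems of Montel and Hurwitz, a subsequence converges locally uniformly to a map which is constant or univalent. At boundary points of the sheets, $\omega_r$ provides equicontinuity. A diagonal argument gives continuous maps $F:X_\pm\to\Dh$ with
\begin{equation}\label{eqn-conv}
\phi_r(z_r)\to F(z)\quad\text{whenever }z_r\to z .
\end{equation}
These agree at glued points, so they define a continuous map $F:\cD\to\Dh$. Since $F(\eta(0))=0$ and $|F(\eta(1))|=1$, it is not constant on either sheet. The connected sets $O$ exhaust the interior of each sheet. So on each such interior, $F$ is injective and either conformal or anticonformal.

Let $R\in\mathbb N$. Every point of $X_\pm$ outside some compact set can be joined to a boundary point with parameter larger than $R$ by a path avoiding the closed ball of radius $R+1$ about the root. Such a path can be approximated by paths in $Q_\pm$. The bound on $\omega_r^\infty(R)$ thus shows that $F(z)\to\infty$ as $z\to\infty$. Setting $F(\infty)=\infty$ makes $F$ continuous on $\Dh$.

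\step{Step 3: injectivity.}
Suppose $F(x)=F(y)$ with $x\in\cD$, $y\in\Dh$ and $x\ne y$. Take $x_r\to x$, and $y_r\to y$ if $y\neq\infty$. Join $\phi_r(x_r)$ to $\phi_r(y_r)$, or to $\infty$ if $y=\infty$, by a shortest spherical arc. The length of this arc tends to zero. Pull it back to $Q_*$ and stop it on first reaching distance $\ep r$ from $x_r$, where $0<\ep<D_h(x,y)$ and $D_h(x,\infty)=\infty$. By (M1), (M2) and \eqref{eqn-conv}, these paths converge along a subsequence to a compact connected set $\cK\subset\cD$ of positive diameter on which $F$ is constant.

The set $\cK$ has no isolated points, and $F$ is injective on the interior of each sheet. So $\cK$ is contained in $\eta\cup\partial\cD$, and therefore contains a boundary arc of a sheet. But a holomorphic or antiholomorphic map of a half-plane which extends continuously to a constant on a boundary arc is constant, by Schwarz reflection. This contradicts Step 2.

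\step{Step 4: identification.}
Thus $F:\Dh\to\Dh$ is continuous and injective. In the chordal case it maps the boundary circle into itself, hence onto itself. In all cases it follows that $F$ is a homeomorphism. It therefore has the same orientation on both sheets. By removability, $F$ is conformal or anticonformal on all of $\Dh$. It fixes $0$ and $\infty$, so $F(z)=cz$ or $F(z)=c\bar z$. In the chordal case $F$ preserves the negative real axis, which is the unglued ray of the left sheet. There $F(z)=cz$ with $c>0$.

\step{Step 5: convergence of the triples.}
Given $s>0$, choose $R$ so that $|F|>s$ on $\{z:D_h(0,z)=R\}$. The set $\phi_r^{-1}(\{|z|\le s\})$ is connected and contains $\lambda(0)$. By (M1), (M2) and \eqref{eqn-conv}, for large $r$ it contains no point at distance $Rr$ from $\lambda(0)$. So it lies within that distance of $\lambda(0)$.

Consequently, if $w_r\to w\in\cD$, then every subsequential limit of $\phi_r^{-1}(w_r)$ is $F^{-1}(w)$. By (M1), the distance functions defined by $\phi_r$ converge locally uniformly to $D_h(F^{-1}\cdot,F^{-1}\cdot)$. By \eqref{eqn-conv} and the convergence of the area measures and boundary paths of the sheets, the measures converge vaguely to $F_*\mu_h$ and the curves converge locally uniformly to $F\circ\eta$. By (M2), (M3) and the preceding paragraph, the curves are uniformly close to $\infty$ at large times. So they converge uniformly in the spherical metric.

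The function $s\mapsto F_*\mu_h(|z|<s)$ is strictly increasing, unbounded, and tends to $0$ as $s\to0$. Hence the dilation factors which normalize the discrete measures converge to the one which normalizes $F_*\mu_h$. In the chordal case we conclude that $(\mu_r,\eta_r,D_r)\to(\mu_h,\eta,D_h)$. The subsequence in Step 1 was arbitrary, so this holds a.s.\ along the whole realization. Since the initial sequence was also arbitrary, Theorem~\ref{thm-chordal} follows.

In the whole-plane cases we obtain the same conclusion modulo the group $\mathrm O(2)$ of rotations and reflections. Hence expectations converge for all bounded continuous $\mathrm O(2)$-invariant functions of the triple. The discrete laws are $\mathrm O(2)$-invariant, because of the uniform rotation and the reflection symmetry of the \UI{}. The continuum laws are $\mathrm O(2)$-invariant as well. So averaging an arbitrary bounded continuous function over $\mathrm O(2)$ changes neither expectation. This proves Theorem~\ref{thm-plane}.
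\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHS} M.~Ang, N.~Holden and X.~Sun. The SLE loop via conformal welding of quantum disks. \emph{Electron. J. Probab.} 28, 2023.
\bibitem{AJKS} K.~Astala, P.~Jones, A.~Kupiainen and E.~Saksman. Random conformal weldings. \emph{Acta Math.} 207, 2011.
\bibitem{BG} J.~Bouttier and E.~Guitter. Distance statistics in quadrangulations with a boundary, or with a self-avoiding loop. \emph{J. Phys. A} 42, 2009.
\bibitem{CC} A.~Caraceni and N.~Curien. Self-avoiding walks on the UIPQ. arXiv:1609.00245.
\bibitem{CL14} N.~Curien and J.-F.~Le Gall. The Brownian plane. \emph{J. Theoret. Probab.} 27, 2014.
\bibitem{CL17} N.~Curien and J.-F.~Le Gall. Scaling limits for the peeling process on random maps. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.
\bibitem{CM} N.~Curien and G.~Miermont. Uniform infinite planar quadrangulations with a boundary. \emph{Random Structures Algorithms} 47, 2015.
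\bibitem{DMS} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.
\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.
\bibitem{GR} J.~Gill and S.~Rohde. On the Riemann surface type of random planar maps. \emph{Rev. Mat. Iberoam.} 29, 2013.
\bibitem{GM} E.~Gwynne and J.~Miller. Convergence of the self-avoiding walk on random quadrangulations to SLE$_{8/3}$ on $\sqrt{8/3}$-Liouville quantum gravity. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021. arXiv:1608.00956.
\bibitem{GMhalf} E.~Gwynne and J.~Miller. Scaling limit of the uniform infinite half-plane quadrangulation in the Gromov--Hausdorff--Prokhorov-uniform topology. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{GMglue} E.~Gwynne and J.~Miller. Metric gluing of Brownian and $\sqrt{8/3}$-Liouville quantum gravity surfaces. \emph{Ann. Probab.} 47, 2019.
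\bibitem{GMdisk} E.~Gwynne and J.~Miller. Convergence of the free Boltzmann quadrangulation with simple boundary to the Brownian disk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.
\bibitem{GMuniq} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
\bibitem{GMS} E.~Gwynne, J.~Miller and S.~Sheffield. The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem{HS} N.~Holden and X.~Sun. Convergence of uniform triangulations under the Cardy embedding. \emph{Acta Math.} 230, 2023.
\bibitem{HY} N.~Holden and P.~Yu. The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10505.
\bibitem{HWWM} W.~Huang, R.~Wang, Y.~Wu and D.~Meng. Le Gall's metric conjecture for circle packings of uniform simple triangulations. arXiv:2612.01876.
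\bibitem{JS} P.~Jones and S.~Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.} 38, 2000.
\bibitem{KMS} A.~Kupiainen, M.~McAuley and E.~Saksman. Conformal welding of independent Gaussian multiplicative chaos measures. arXiv:2305.18062.
\bibitem{LG} J.-F.~Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41, 2013.
\bibitem{Leh} T.~Leh\'ericy. First-passage percolation in random planar maps and Tutte's bijection. \emph{Electron. J. Probab.} 27, 2022.
\bibitem{Mie} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210, 2013.
\bibitem{OAI} OpenAI. Canonical conformal limits of subcritical FK planar maps. Preprint, September 24, 2026, \texttt{github.com/openai/math}.
\bibitem{RS} S.~Rohde and O.~Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161, 2005.
\bibitem{She} S.~Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44, 2016.
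\end{thebibliography}

\end{document}
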